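\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SR}[1]{\Sigma_{#1}\R}
\newcommand{\RealGen}{\ensuremath{\mathsf{RealGen}}}
\newcommand{\UniGen}{\ensuremath{\mathsf{UniGen}}}
\newcommand{\Canonical}{\ensuremath{\mathsf{Canonical}}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\coNP}{\ensuremath{\mathsf{coNP}}}
\newcommand{\PSPACE}{\ensuremath{\mathsf{PSPACE}}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Face}{\operatorname{Face}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\algnotext{EndIf}

\begin{document}
\title{Uniform Witness Generation over the Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

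\section*{ABSTRACT}
Witnesses of a Boolean constraint can be sampled uniformly, and counted approximately, by hashing their bits and calling a solver. This method does not apply to nonlinear real arithmetic, where two witnesses can agree on exponentially many digits. We show that short bit strings can nevertheless stand in for real witnesses: if a formula has a bounded number of quantifier alternations and finitely many witnesses, then each witness is the only solution of a polynomial-size formula with one more alternation. This gives exactly uniform generation and multiplicative approximate counting in randomized polynomial time, relative to a solver for three more alternations. It also determines the structure of the real polynomial hierarchy. For every $j\ge1$, level $j+2$ of that hierarchy equals level $j$ of the Boolean polynomial hierarchy with an oracle for exists-forall real sentences.

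\section{Introduction}
Constrained-random verification draws test inputs from the solutions of a set of constraints. It works best when no solution is favored over another. For Boolean constraints, hashing provides such guarantees. Random equations on the bits of a witness cut the solution space into small cells, and a SAT solver lists one of the cells. The {\UniGen} algorithm of Chakraborty, Meel and Vardi~\cite{CMV14} made this approach practical by hashing only an \emph{independent support}, a set of bits that determines the whole witness. Their paper closes by asking for generators with comparable guarantees for satisfiability modulo theories (SMT).

For bit-vectors and bounded linear arithmetic, one can still hash short encodings of witnesses, or of nearby grid points. Nonlinear real arithmetic is different. The constraints
\[
y_0=\tfrac12,\qquad y_{j+1}=y_j^2\quad(0\le j<n),\qquad (x^2-2)(x^2-2-y_n)=0,\qquad x>0
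\]
allow two values of $x$, at distance less than $2^{-2^n}$. A constraint of polynomial size can have exponentially many witnesses, arranged in nested clusters at exponentially many scales. No polynomial number of leading digits tells them apart. The usual exact representations, by a minimal polynomial and an isolating interval or a Thom encoding, have exponential length. It is therefore not clear what should be hashed. To our knowledge, it was not known whether uniform generation or approximate counting of real witnesses reduces to deciding real sentences with any fixed number of quantifier alternations.

In this paper, we give such a reduction. We show that every real witness has a \emph{name} of polynomial length, which locates it relative to other witnesses. The bits of the name serve as an independent support, and give an exactly uniform generator that we call {\RealGen}. Names also let us replace real quantifiers by Boolean ones. We use this to prove that two alternating blocks of real quantifiers, placed under Boolean quantifiers, capture every higher level of the real polynomial hierarchy.

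These are complexity results, and they answer the question about SMT only in part. The solver that {\RealGen} calls must handle quantifier alternation, even when the input constraint has none. We do not show that a quantifier-free solver suffices, and we make no claim about practical performance.

\section{Notation and Preliminaries}\label{sec:prelims}
Formulas are first-order formulas over the real numbers, built from $+$, $\times$, $<$, $=$ and rational constants written in binary. Boolean and bit-vector variables are modeled by real variables restricted to $\{0,1\}$. We write $|F|$ for the length of $F$. A formula is $\Sigma_k$ if it has a prefix of at most $k$ alternating blocks of quantifiers, the first existential, followed by a quantifier-free part. Its negation is $\Pi_k$. Throughout, $k\ge1$ is a constant, and polynomials may depend on it. A conjunction of $\Sigma_k$ formulas can be rewritten as a $\Sigma_k$ formula. A conjunction of $\Sigma_k$ and $\Pi_k$ formulas can be rewritten as a $\Sigma_{k+1}$ formula.

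A \emph{witness} of $F(x)$ is a point $x\in\R^n$ satisfying $F$, and $R_F$ is the set of all witnesses. The free variables thus act as the sampling variables. An ordinary quantifier-free SMT constraint, projected on any set of its variables, is a $\Sigma_1$ formula. A \emph{uniform generator} returns every witness with the same probability, and may return the failure symbol $\bot$. An \emph{$(\varepsilon,\delta)$ counter} returns, with probability at least $1-\delta$, a number within a factor $1+\varepsilon$ of $|R_F|$. Logarithms are to base two. For an integer $e$, the number $2^e$ is defined by a $\Sigma_1$ formula of length polynomial in $\log(2+|e|)$, using repeated squaring.

The class $\SR{k}$ consists of the languages that reduce in polynomial time to the truth of $\Sigma_k$ sentences, and $\Pi_k\R$ consists of their complements. These classes form the \emph{real polynomial hierarchy}. Its first level is known as $\exists\R$, and all its levels lie in {\PSPACE}~\cite{Ren92}. We write $(\Sigma_j^p)^{A}$ for level $j$ of the Boolean polynomial hierarchy relative to an oracle in $A$. One inclusion between these classes is routine:
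\begin{equation}\label{eq:easy}
(\Sigma_j^p)^{\SR{k}}\subseteq\SR{j+k}.
\end{equation}
Indeed, the innermost Boolean block can quantify over the oracle queries and their answers. The statement that given bits encode a true $\Sigma_k$ sentence is itself a $\Sigma_k$ formula of polynomial size. This formula evaluates the encoded sentence gate by gate, with the uniquely determined gate values placed in its last block.

We use three published results.

\begin{fact}[Quantifier elimination~\cite{Ren92,BPR96}]\label{fact:qe}
For every $k$ there is a polynomial $q_k$ with the following property. Every $\Sigma_k$ formula of length $s$ is equivalent to a Boolean combination of sign conditions on at most $2^{q_k(s)}$ integer polynomials, whose degrees and coefficient bit-lengths are at most $2^{q_k(s)}$.
\end{fact}

\begin{fact}[Boolean generation and counting~\cite{BGP00,Sto85,JVV86}]\label{fact:bgp}
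Let $A$ be a language, and for an input $z$ and a length $\ell$ let $C=\{\nu\in\{0,1\}^\ell:(z,\nu)\in A\}$. With an $\NP^A$ oracle, there is a uniform generator for $C$ whose failure probability is at most $\delta$ when $C\ne\emptyset$. It runs in time polynomial in $|z|$, $\ell$ and $\log(1/\delta)$. With the same oracle, there is an $(\varepsilon,\delta)$ counter for $C$ whose running time is polynomial in these quantities and $1/\varepsilon$.
\end{fact}

Fact~\ref{fact:bgp} is usually stated for $A\in\mathsf{P}$. The algorithms access $C$ only through membership tests inside {\NP} queries, so they apply to every $A$.

\begin{fact}[Compact normal form~\cite{SS24}]\label{fact:compact}
For every $k$, it is $\SR{k}$-hard to decide sentences of the form
\[
\exists x_1\in[0,1]^n\ \forall x_2\in[0,1]^n\ \cdots\ Q\,x_k\in[0,1]^n:\ \psi(x_1,\dots,x_k),
\]
where the quantifiers alternate and $\psi$ is a single polynomial equation or inequality.
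\end{fact}

Fact~\ref{fact:compact} is needed only for Theorem~\ref{thm:hier} and its corollary.

\section{Related Work}
For Boolean constraints, the reduction from generation to decision is well understood. Stockmeyer~\cite{Sto85} showed how to count approximately with an {\NP} oracle. Jerrum, Valiant and Vazirani~\cite{JVV86} related counting to almost-uniform generation, and Bellare, Goldreich and Petrank~\cite{BGP00} achieved exact uniformity. Later work made hashing practical~\cite{CMV14} and studied the number of solver calls that it needs~\cite{DM22,CCKM23}. All of these algorithms assume that a witness is a short bit string. We use them unchanged, after supplying the bit strings.

The closest work in SMT is that of Chistikov, Dimitrova and Majumdar~\cite{CDM17}. They count approximately in bounded integer arithmetic, and estimate volumes in linear real arithmetic by discretizing on a grid. Word-level hashing handles bit-vectors~\cite{CMMV16}. Koiran~\cite{Koi95} approximates the volume of definable sets up to an additive error. A grid can estimate a volume that is not too small. It cannot count isolated algebraic points, or sheets of a solution set that lie doubly exponentially close together.

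Exact counting over the reals was studied by Meer~\cite{Mee00} and by B\"urgisser and Cucker~\cite{BC06}, and it can be carried out in polynomial space. Grigoriev~\cite{Gri00} locates a point among exponentially many sign conditions with polynomially many sign tests, and Koiran and Perifel~\cite{KP09} implement this idea in polynomial space. Their tests are products of exponentially many polynomials, so they do not give short formulas.

Sontag~\cite{Son85} proved that, without multiplication, real quantifiers with bounded alternation give exactly the Boolean polynomial hierarchy. His proof uses the fact that linear systems have short rational solutions. With multiplication, Schaefer and \v{S}tefankovi\v{c}~\cite{SS24} established normal forms at every level. Theorem~\ref{thm:hier} is a nonlinear counterpart of Sontag's theorem, with the second level taking the place of polynomial time.

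Our proofs borrow several ideas. Identifying a member of a family by a few of its properties is the subject of teaching or witness sets~\cite{KLRS96}, which can be exponentially large in our setting. We use a sequence of jumps instead, resembling the rankers of two-variable logic on words~\cite{WI09}. The rank that bounds the number of jumps is in the spirit of Littlestone's dimension~\cite{Lit88}. The proof of Theorem~\ref{thm:hier} uses the chain-rule property of conservative fields~\cite{BP21}, and the principle that a generic linear perturbation leaves finitely many critical points~\cite{DIL16}.

\section{The RealGen Algorithm}\label{sec:algorithm}
Let $F$ be a $\Sigma_k$ formula with finitely many witnesses. By quantifier elimination, there is an integer $L$, polynomial in $|F|$, for which $R_F$ is \emph{$L$-bounded}. This means that $|R_F|\le2^L$, and that whenever two witnesses differ in a coordinate, the difference has absolute value between $2^{-2^L}$ and $2^{2^L}$. We take $L\ge n$. The construction of names rests on two observations.

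The first is that, although the position of a witness has no short description, the approximate distance between two witnesses does. It is a floating-point number with a short mantissa and a short exponent. A \emph{test} is a triple of integers $\tau=(i,e,m)$ with $1\le i\le n$, $|e|\le2^L+2$ and $0\le m<5\cdot2^L$. A witness $x$ \emph{passes} $\tau$ if
\begin{equation}\label{eq:test}
\exists y\ \bigl(F(y)\ \wedge\ m2^e\le y_i-x_i<(m+1)2^e\bigr).
\end{equation}
A test takes $O(L)$ bits to write, and (\ref{eq:test}) is a $\Sigma_k$ formula of polynomial size. Any two witnesses disagree on some test. Otherwise, the witnesses would contain an approximate arithmetic progression with more than $2^L$ members.

There are exponentially many tests, so we cannot record all their outcomes. Nor can we always choose a few tests that single out a given witness. For example, the zero vector cannot be separated from all the unit vectors without inspecting every coordinate. The second observation is that a few tests do suffice if we may use them to \emph{move} through the witnesses. Order the witnesses lexicographically by $\prec$. A \emph{term} is a conjunction of tests and negated tests, which we call its literals. A \emph{jump} along a term $P$ goes from the current witness to the next one that satisfies $P$. Starting before the first witness, we can reach any witness in at most $L+1$ jumps, using terms of at most $L$ literals. The same is true in the reverse order.

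A \emph{name} $\nu$ is a pair of nonempty sequences of terms, $(P_1,\dots,P_r)$ and $(P'_1,\dots,P'_{r'})$. Each sequence has at most $L+1$ terms, and each term has at most $L$ literals. The name stands for the formula $D_\nu(x)$, which says that there are witnesses
\begin{equation}\label{eq:name}
z_1\prec z_2\prec\dots\prec z_r=x\qquad\text{and}\qquad z'_1\succ z'_2\succ\dots\succ z'_{r'}=x
\end{equation}
such that each $z_a$ satisfies $P_a$ and each $z'_a$ satisfies $P'_a$. Suppose that both sequences of jumps end at the same witness. The first chain then prevents $x$ from lying before that witness, and the second prevents it from lying after. Since the literals are $\Sigma_k$ or $\Pi_k$, the formula $D_\nu$ is $\Sigma_{k+1}$. We encode names as strings of a fixed length $\ell=O(L^3)$, and let $D_\nu$ be false if $\nu$ is malformed.

\begin{algorithm}[htb]
\caption{$\RealGen(F,\delta)$}\label{alg:gen}
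\begin{algorithmic}[1]
\Statex /* $F$ is a $\Sigma_k$ formula, and $R_F$ is finite and nonempty */
\State Compute $L$ and $\ell$ from $|F|$;
\State Let $C$ denote $\{\nu\in\{0,1\}^\ell:\Canonical(F,L,\nu)\}$;
\State Draw $\nu$ from $C$ by the generator of Fact~\ref{fact:bgp}, with failure probability at most $\delta$;
\If{$\nu=\bot$} \Return $\bot$;
\Else\ \Return $D_\nu$;
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[htb]
\caption{$\Canonical(F,L,\nu)$}\label{alg:can}
\begin{algorithmic}[1]
\If{$D_\nu$ does not have exactly one solution} \Return false;
\EndIf
\If{for some $\nu'<\nu$, $D_{\nu'}$ has exactly one solution and $D_\nu\wedge D_{\nu'}$ is satisfiable}
\State \Return false;
\EndIf
\State \Return true;
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:gen} gives the pseudocode of {\RealGen}. A witness may have many names, and their number varies from one witness to another. The predicate in Algorithm~\ref{alg:can} therefore keeps only the least name of each witness, in the lexicographic order on strings. This predicate is never evaluated by enumeration. It appears inside the queries sent to the solver, together with hash constraints on the bits of $\nu$.

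\medskip
\noindent\textbf{\emph{Using the output:}} The generator returns an exact description of a witness, as the only solution of $D_\nu$. Whether the witness has a $\Sigma_{k+1}$ property $G$ is decided by the query $\exists x\,(D_\nu(x)\wedge G(x))$. In particular, binary search gives a floating-point approximation of each coordinate, with polynomially many significant digits.

\medskip
\noindent\textbf{\emph{Guarantees:}} The following two theorems are proved in the Appendix.

\begin{theorem}\label{thm:names}
Let $F$ be a $\Sigma_k$ formula with finitely many witnesses. Every witness of $F$ is the only solution of $D_\nu$ for some name $\nu$. Names have length polynomial in $|F|$, and $D_\nu$ is a $\Sigma_{k+1}$ formula computable from $F$ and $\nu$ in polynomial time.
\end{theorem}

\begin{theorem}\label{thm:gen}
Let $F$ be a $\Sigma_k$ formula with $0<|R_F|<\infty$. Then $\RealGen(F,\delta)$ returns every witness with the same probability, and returns $\bot$ with probability at most $\delta$. It runs in time polynomial in $|F|$ and $\log(1/\delta)$, relative to an oracle in
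\[
(\Sigma_2^p)^{\SR{k+1}}\subseteq\SR{k+3}.
\]
Relative to the same oracle, there is an $(\varepsilon,\delta)$ counter for $\Sigma_k$ formulas with finitely many witnesses. Its running time is polynomial in $|F|$, $1/\varepsilon$ and $\log(1/\delta)$.
\end{theorem}

Neither theorem assumes that the witnesses are well separated or well conditioned. Only one of the three additional blocks of quantifiers ranges over the reals; the other two are Boolean. The isolated witnesses of an arbitrary $\Sigma_k$ formula form a finite set defined by a $\Sigma_{k+1}$ formula, so the theorems apply to them as well. Examples include the isolated real solutions of a polynomial system and the isolated equilibria of a game.

\medskip
\noindent\textbf{\emph{Continuous inputs:}} Many constraints have continuous inputs $u$ that determine the other variables $w$ up to finitely many choices. Suppose that $F(u,w)$ forces $u\in[0,1]^d$ and has finitely many witnesses for each $u$. The natural measure of its solution set is
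\[
\vol(F)=\int_{[0,1]^d}\bigl|\{w:F(u,w)\}\bigr|\,du .
\]
Let $F_B$ be $F$ with the added constraint that each coordinate of $u$ lies in $\{a2^{-B}:0\le a<2^B\}$, where $a$ is an integer given by $B$ Boolean variables. The variables $w$ are not discretized, and all equations in $F$ continue to hold exactly.

\begin{theorem}\label{thm:cont}
There is a polynomial $p$ such that, for every such $\Sigma_k$ formula $F$ and every $B\ge1$,
\[
\Bigl|\,2^{-Bd}\,|R_{F_B}|-\vol(F)\Bigr|\le2^{\,p(|F|)-B}.
\]
\end{theorem}

Suppose that $\vol(F)\ge2^{-b}$. Applying Theorem~\ref{thm:gen} to $F_B$ then gives an $(\varepsilon,\delta)$ estimate of $\vol(F)$, in time polynomial in $|F|$, $b$, $1/\varepsilon$ and $\log(1/\delta)$. Theorem~\ref{thm:cont} also applies to $F\wedge G$. Hence, for $B$ polynomial in $|F|$, $b$, $s$ and $\log(1/\varepsilon)$, a uniform witness of $F_B$ satisfies each $\Sigma_k$ property $G$ of length at most $s$ with probability within $\varepsilon$ of $\vol(F\wedge G)/\vol(F)$.

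\section{Consequences for Quantified Constraints}\label{sec:hier}
In the Boolean polynomial hierarchy, each level is obtained from the previous one by nondeterminism with an oracle. The usual proof fails over the reals, because the value chosen for an outer variable cannot be written into an oracle query. A name can be written there, but naming a witness of a $\Sigma_k$ formula costs an alternation. To gain anything, we must confine the good choices to a finite set whose definition is simple, regardless of $k$. First-order optimality conditions provide such a set, and its definition is existential.

\begin{theorem}\label{thm:hier}
For every $j\ge1$,
\[
\SR{j+2}=(\Sigma_j^p)^{\SR{2}}.
\]
\end{theorem}

In particular, $\SR{3}=\NP^{\SR{2}}$. The oracle of Theorem~\ref{thm:gen} can also be taken in $(\Sigma_{k+1}^p)^{\SR{2}}$. Thus, for every $k$, generation and counting need only exists-forall reasoning about real numbers, with all other quantifiers Boolean. Another consequence is that upper bounds for the second level propagate to the entire hierarchy.

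\begin{corollary}\label{cor:collapse}
If $\SR{2}=\Pi_2\R$, then $\SR{k}=\SR{2}$ for every $k\ge2$. If $\SR{2}$ is contained in the Boolean polynomial hierarchy, or in the counting hierarchy, then so is every $\SR{k}$.
\end{corollary}

\section{Conclusion}
Hashing needs short bit strings that identify witnesses. Nonlinear real constraints do not come with such strings, but they can be built from the relative positions of the witnesses. This extends uniform generation and approximate counting to real arithmetic, and shows that real quantifiers beyond two blocks can be made Boolean.

Three questions remain open. The first is whether an $\exists\R$ oracle alone suffices to sample the witnesses of a quantifier-free constraint. The second is whether $\SR{2}=\NP^{\exists\R}$. The negated tests in a name are the obstacle in our proof. The third is whether volumes that are doubly exponentially small can be approximated multiplicatively with a bounded number of alternations.

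\clearpage
\appendix
\section*{APPENDIX}
We first construct names and prove Theorems~\ref{thm:names}--\ref{thm:cont}. We then turn to Theorem~\ref{thm:hier}. Besides Facts~\ref{fact:qe}--\ref{fact:compact}, we use the following basic properties of semialgebraic sets~\cite{vdD98}: cell decomposition, the existence of semialgebraic choice functions, and the fact that a semialgebraic function is $C^2$ outside a closed set of lower dimension.

\subsection*{Names, generation and counting}
The first lemma collects the bounds that follow from quantifier elimination.

\begin{lemma}\label{lem:bounds}
For every $k$ there is a polynomial $L_k$ such that the following hold for every $\Sigma_k$ formula $F(w,x)$, with $L=L_k(|F|)$.
\begin{enumerate}
\item[(a)] For every real value of the parameters $w$, if $\{x:F(w,x)\}$ is finite, then it has at most $2^L$ elements.
\item[(b)] If there are no parameters and $R_F$ is finite, then $R_F$ is $L$-bounded. Moreover, every nonzero coordinate of a witness has absolute value at least $2^{-2^L}$.
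\end{enumerate}
\end{lemma}
\begin{proof}
The projection of the solution set on one coordinate is defined by a $\Sigma_k$ formula of length $O(|F|)$. Apply Fact~\ref{fact:qe} to this formula, write $2^q$ for the resulting bound, and substitute the value of $w$. Every point of the projection is a root of one of the polynomials that are not identically zero after substitution. Otherwise, all signs would be constant near that point, and the projection would be infinite. Each coordinate therefore takes at most $4^q$ values, and there are at most $4^{qn}$ solutions. This proves (a).

For (b), apply the same argument to the projection and to the set $\{x_i-x'_i:x,x'\in R_F\}$, which is also finite and $\Sigma_k$. Their elements are roots of nonzero integer polynomials with coefficients of at most $2^q$ bits, for a polynomially bounded $q$. By Cauchy's bound, applied to each polynomial and to its reversal, the nonzero roots have absolute values between $2^{-2^q-1}$ and $2^{2^q+1}$.
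\end{proof}

The next lemma shows that tests distinguish witnesses. It holds for any $L$-bounded set $R$, with the condition $F(y)$ in (\ref{eq:test}) read as $y\in R$.

\begin{lemma}\label{lem:separate}
If $R\subseteq\R^n$ is $L$-bounded, then any two distinct points of $R$ disagree on some test.
\end{lemma}
\begin{proof}
Call the points $x$ and $x'$, in an order such that $\Delta=x'_i-x_i>0$ for some $i$. Choose the integer $e$ for which $u=2^e$ satisfies $2u\le\Delta<4u$. Then $|e|\le2^L+2$. Let $A$ be the projection of $R$ on coordinate $i$, and let $N=2^L$.

Suppose that $x'$ passes every test that $x$ passes. We construct elements $x_i=a_0<a_1<\dots<a_N$ of $A$ with $a_t-x_i\le5tu$. Given $a_t$ with $t<N$, let $m=\lfloor(a_t-x_i)/u\rfloor$. Then $0\le m<5N$, so $(i,e,m)$ is a test, and $x$ passes it. Hence $x'$ passes it too, and there is $a_{t+1}\in A$ such that both $a_{t+1}-x'_i$ and $a_t-x_i$ lie in $[mu,(m+1)u)$. Subtracting gives
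\[
0<\Delta-u<a_{t+1}-a_t<\Delta+u<5u,
\]
which continues the construction. Thus $|A|\ge N+1$, contradicting $|R|\le N$.
\end{proof}

We now bound the number of jumps. This lemma uses no arithmetic.

\begin{lemma}\label{lem:jump}
Let $R$ be a linearly ordered set with at most $2^L$ elements, equipped with Boolean tests such that any two elements disagree on some test. For every $x\in R$ there are terms $P_1,\dots,P_r$, with $1\le r\le L+1$ and at most $L$ literals each, that have the following property. If $z_0=-\infty$ and $z_a$ is the least element above $z_{a-1}$ satisfying $P_a$, then all the $z_a$ exist and $z_r=x$.
\end{lemma}
\begin{proof}
Say that two terms \emph{clash} if one contains a test and the other contains its negation. For nonempty $U\subseteq R$, let $\rk(U)$ be the largest $d$ for which there are $2^d$ pairwise clashing terms, each having at most $d$ literals and each satisfied by some element of $U$. Put $\rk(\emptyset)=-1$. The empty term shows that nonempty sets have rank at least $0$. No element satisfies two clashing terms, so $\rk(U)\le\log|U|\le L$. Rank is monotone under inclusion.

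Below, intervals are subsets of $R$. Suppose that the current position is $z<x$, and let $d=\rk((z,x])$. It suffices to find a term of at most $d$ literals whose jump lands at some $z'\le x$ with $\rk((z',x])<d$. After at most $L+1$ such jumps the interval is empty, and the position is $x$.

Let $v$ be the largest element of $(z,x]$ with $\rk([v,x])=d$. It exists because the least element of $(z,x]$ qualifies. By maximality, $\rk((v,x])<d$. Let $\mathcal P$ be a family of $2^d$ terms certifying the rank of $[v,x]$.

We claim that some $P\in\mathcal P$ is satisfied by no element of $(z,v)$. Suppose not. Then each $P\in\mathcal P$ is satisfied by an element of $(z,v)$ and by an element of $[v,x]$. These two elements disagree on some test $\tau_P$. Consequently, both $P\wedge\tau_P$ and $P\wedge\neg\tau_P$ are satisfied in $(z,x]$. We obtain $2^{d+1}$ terms of at most $d+1$ literals. Two of them that come from the same $P$ clash on $\tau_P$, and two that come from different members of $\mathcal P$ clash because those members do. Hence $\rk((z,x])\ge d+1$, a contradiction.

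For the term $P$ given by the claim, the jump from $z$ lands at some $z'\in[v,x]$. Then $(z',x]\subseteq(v,x]$, so $\rk((z',x])<d$.
\end{proof}

For later use, we state the naming property with real parameters. For a formula $F(w,x)$, the formula $D_\nu(w,x)$ is built as in Section~\ref{sec:algorithm}, with $w$ left free in every copy of $F$.

\begin{lemma}\label{lem:names}
Let $F(w,x)$ be a $\Sigma_k$ formula, and fix a real value of $w$ for which $R=\{x:F(w,x)\}$ is $L$-bounded. For each $x^*\in R$ there is a name $\nu$ such that $x^*$ is the only solution of $D_\nu(w,\cdot)$. The formula $D_\nu$ is $\Sigma_{k+1}$, and it can be constructed in time polynomial in $|F|$ and $L$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:separate}, Lemma~\ref{lem:jump} applies to $R$ with the order $\prec$, and also with the reverse order. Let $\nu$ consist of the two resulting sequences of terms for $x^*$. The landing points of the jumps show that $x^*$ satisfies $D_\nu$.

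Conversely, let $x$ satisfy $D_\nu$, with chains as in (\ref{eq:name}). Let $z^*_1,\dots,z^*_r=x^*$ be the landing points of the first sequence. We show by induction that $z_a\succeq z^*_a$. The element $z_a$ satisfies $P_a$ and, for $a>1$, lies above $z_{a-1}\succeq z^*_{a-1}$. Since $z^*_a$ is the least element above $z^*_{a-1}$ that satisfies $P_a$, we get $z_a\succeq z^*_a$. Hence $x\succeq x^*$. The second chain gives $x\preceq x^*$ in the same way.

The formula $D_\nu$ consists of existential quantifiers over a conjunction of $O(L)$ copies of $F$, $O(L)$ lexicographic comparisons, and $O(L^2)$ copies of (\ref{eq:test}) or its negation. Each conjunct is $\Sigma_k$ or $\Pi_k$ and has polynomial size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:names}]
Combine Lemma~\ref{lem:bounds}(b) with Lemma~\ref{lem:names}. A name contains $O(L^2)$ literals of $O(L)$ bits each.
\end{proof}

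\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Every solution of a formula $D_\nu$ is a witness of $F$. By Theorem~\ref{thm:names}, every witness is the only solution of at least one such formula, and {\Canonical} accepts exactly the least of the corresponding strings. The map sending $\nu\in C$ to the solution of $D_\nu$ is therefore a bijection from $C$ to $R_F$.

Whether $D_\nu$ has exactly one solution is decided by the two $\Sigma_{k+1}$ sentences
\[
\exists x\,D_\nu(x)\qquad\text{and}\qquad\exists x\,\exists x'\,\bigl(D_\nu(x)\wedge D_\nu(x')\wedge x\ne x'\bigr).
\]
Satisfiability of $D_\nu\wedge D_{\nu'}$ is also a $\Sigma_{k+1}$ sentence. Hence the language $A$ accepted by {\Canonical} lies in $\coNP^{\SR{k+1}}$, and $\NP^A\subseteq(\Sigma_2^p)^{\SR{k+1}}$. The theorem follows from Fact~\ref{fact:bgp} and (\ref{eq:easy}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
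Let $h(u)=|\{w:F(u,w)\}|$. By Lemma~\ref{lem:bounds}(a), $h\le H$ for some $H=2^{\mathrm{poly}(|F|)}$.

Fix all coordinates of $u$ but one, and call that coordinate $t$. Say that $t$ is \emph{regular} if, for all sufficiently small $\rho>0$, there is $\eta>0$ such that the following hold whenever $|t'-t|<\eta$. Each solution $w$ at $t$ is within $\rho$ of exactly one solution at $t'$, and each solution at $t'$ is within $\rho$ of a solution at $t$. Taking $\rho$ below half the least distance between the solutions at $t$ shows that $h$ is constant near a regular point.

By cell decomposition, the line can be cut at finitely many points so that, over each remaining interval, the solutions form finitely many disjoint graphs of continuous functions. All but finitely many points are therefore regular. The irregular points are defined by a formula of polynomial length with $k+O(1)$ blocks, with the other coordinates of $u$ as parameters. By Lemma~\ref{lem:bounds}(a), there are at most $J=2^{\mathrm{poly}(|F|)}$ of them.

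On this line, $h$ is thus constant on all but at most $J$ of the intervals $[a2^{-B},(a+1)2^{-B})$. Replacing the integral over $t$ by the average over the grid changes it by at most $JH2^{-B}$. Doing so for each coordinate in turn gives a total error of at most $dJH2^{-B}$.
\end{proof}

\subsection*{Replacing real quantifiers by Boolean ones}
Fix $j\ge1$, and let $k=j+2$ and $I=[0,1]^n$. By (\ref{eq:easy}) and Fact~\ref{fact:compact}, it suffices to decide the sentences of Fact~\ref{fact:compact} in $(\Sigma_j^p)^{\SR{2}}$. Squaring and changing signs if necessary, we may assume that $\psi$ is $f>0$ or $f\ge0$. In what follows, each $x_i$ denotes a block of $n$ variables, and ``polynomial'' means polynomial in the length of the sentence.

Define $g_k=f$ and
\[
g_{i-1}(x_1,\dots,x_{i-1})=
\begin{cases}
\max_{x_i\in I}g_i(x_1,\dots,x_i)&\text{if $i$ is odd},\\
\min_{x_i\in I}g_i(x_1,\dots,x_i)&\text{if $i$ is even}.
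\end{cases}
\]
Each $g_i$ is a locally Lipschitz semialgebraic function on $\R^{in}$. By compactness, the sentence is true exactly when $g_0>0$, or exactly when $g_0\ge0$, according to the form of $\psi$. The number $g_0$ is the only solution $t$ of $t\le g_0\wedge g_0\le t$, which is a conjunction of a $\Sigma_k$ and a $\Pi_k$ formula. By Lemma~\ref{lem:bounds}(b), either $g_0=0$ or $|g_0|\ge\gamma$, where $\gamma=2^{-2^{L}}$ for a polynomially bounded $L$. Let $\theta=\gamma/2$ if $\psi$ is strict, and $\theta=-\gamma/2$ otherwise. Then
\begin{equation}\label{eq:gap}
\text{the sentence is true if and only if } g_0>\theta,\qquad\text{and}\qquad|g_0-\theta|\ge\gamma/2.
\end{equation}

We write $\partial g$ for the Clarke subdifferential of a locally Lipschitz function $g$. We use the following of its properties~\cite[Chapter~2]{Cla83}.
\begin{enumerate}
\item[(C1)] It is locally bounded and has a closed graph. For any null set, $\partial g(x)$ is the convex hull of the limits of gradients of $g$ along sequences that tend to $x$ and avoid that set.
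\item[(C2)] We have $\partial(-g)=-\partial g$, and adding a $C^1$ function translates $\partial g$ by its gradient. If some variables are fixed, the subdifferential in the remaining variables is contained in the projection of $\partial g$.
\item[(C3)] If $x$ is a local minimum of $g$ on a closed convex set, then $-\partial g(x)$ meets the normal cone of the set at $x$.
\end{enumerate}

For $y,b\in\R^n$, let $\Face(y,b)$ be the condition that $y\in I$ and $b_l\,y_l(1-y_l)=0$ for every $l$. It is closed, and it holds whenever $b$ or $-b$ is normal to $I$ at $y$. Along any semialgebraic curve $(y(s),b(s))$ satisfying this condition,
\begin{equation}\label{eq:face}
b(s)\cdot\dot y(s)=0\quad\text{for all but finitely many } s.
\end{equation}
Indeed, the set where $b_l\ne0$ is a finite union of points and intervals, and on it $y_l$ takes only the values $0$ and $1$.

We define sets $\Lambda_i\subseteq\R^{in}\times\R\times\R^{in}$ for $i=k,\dots,1$. Let $\Lambda_k=\{(x,f(x),\nabla f(x))\}$. Given $\Lambda_i$, let $(x,t,p)\in\Lambda_{i-1}$ if $p$ is a convex combination of $kn+1$ vectors $p^a$, each of which satisfies
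\begin{equation}\label{eq:lambda}
\exists y^a\ \exists b^a:\quad\bigl((x,y^a),\,t,\,(p^a,b^a)\bigr)\in\Lambda_i\ \wedge\ \Face(y^a,b^a).
\end{equation}
Each step makes $kn+1$ copies of the previous definition. Since $k$ is constant, every $\Lambda_i$ has a $\Sigma_1$ definition of polynomial size. The next lemma shows that $\Lambda_i$ contains all subgradients of $g_i$, and that it obeys the chain rule.

\begin{lemma}\label{lem:lambda}
For $1\le i\le k$, the following hold.
\begin{enumerate}
\item[(a)] If $p\in\partial g_i(x)$, then $(x,g_i(x),p)\in\Lambda_i$.
\item[(b)] Along every semialgebraic curve $(x(s),t(s),p(s))$ in $\Lambda_i$, we have $\dot t=p\cdot\dot x$ for all but finitely many $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both claims are immediate for $i=k$. Assume them for some $i\ge2$, and write $g=g_{i-1}$.

(a) The function $g$ is $C^1$ on an open set $\Omega$ whose complement is null. Let $x\in\Omega$, and let $y\in I$ attain the optimum in the definition of $g(x)$. The function $(x',y')\mapsto g_i(x',y')-g(x')$ has constant weak sign on $\R^{(i-1)n}\times I$, and vanishes at $(x,y)$. So $(x,y)$ is an extremum. By (C2) and (C3), there is $b$ with
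\[
(\nabla g(x),b)\in\partial g_i(x,y)\qquad\text{and}\qquad\Face(y,b).
\]
Now let $x$ be arbitrary, and let $p$ be a limit of gradients of $g$ along a sequence in $\Omega$ tending to $x$. The corresponding pairs $(y,b)$ are bounded, so we can pass to a subsequence on which they converge. By (C1) and continuity, their limit satisfies $(p,b)\in\partial g_i(x,y)$, $\Face(y,b)$ and $g_i(x,y)=g(x)$. By the induction hypothesis, $p$ satisfies (\ref{eq:lambda}) with $t=g(x)$. By (C1) and Carath\'eodory's theorem, every element of $\partial g(x)$ is a convex combination of $kn+1$ such limits.

(b) Given a curve in $\Lambda_{i-1}$, choose the convex coefficients and the vectors $p^a,y^a,b^a$ as semialgebraic functions of $s$. For each $a$, the induction hypothesis and (\ref{eq:face}) give
\[
\dot t=p^a\cdot\dot x+b^a\cdot\dot y^a=p^a\cdot\dot x
\]
for all but finitely many $s$. Taking the convex combination proves the claim.
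\end{proof}

For $1\le i\le j$, a point $x\in\R^{(i-1)n}$ and a vector $c\in\R^n$, define
\[
W_i(x,c)=\bigl\{y:\ \exists t\,\exists p\,\exists b\ \ \bigl((x,y),t,(p,b)\bigr)\in\Lambda_i\ \wedge\ \Face(y,b+c)\bigr\}.
\]
This is a subset of $I$, defined by a $\Sigma_1$ formula of polynomial size with parameters $x$ and $c$.

\begin{lemma}\label{lem:finite}
For every $x$, the following hold.
\begin{enumerate}
\item[(a)] For every $c$, the set $W_i(x,c)$ contains all maximizers and all minimizers of $y\mapsto g_i(x,y)+c\cdot y$ on $I$.
\item[(b)] The set of $c$ for which $W_i(x,c)$ is infinite has empty interior.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At such an extremum $y$, properties (C2) and (C3) give $(p,b)\in\partial g_i(x,y)$ with $\Face(y,b+c)$. Apply Lemma~\ref{lem:lambda}(a).

(b) Suppose not. Then, for some coordinate $l$ and all $c$ in a nonempty open set, the projection of $W_i(x,c)$ on coordinate $l$ is infinite. The semialgebraic set
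\[
\{(c,u):\ y_l=u\text{ for some }y\in W_i(x,c)\}
\]
then has dimension $n+1$, and so contains an open box. On this box, choose $y,t,p,b$ as in the definition of $W_i$, as semialgebraic functions of $(c,u)$ with $y_l=u$. Shrink the box so that these functions are $C^2$.

Since $x$ is fixed, Lemma~\ref{lem:lambda}(b) gives $\dot t=b\cdot\dot y$ along every segment in the box, and (\ref{eq:face}) gives $(b+c)\cdot\dot y=0$. By continuity, there are no exceptional points. Hence the function $\sigma=t+c\cdot y$ satisfies $\dot\sigma=y\cdot\dot c$ along every segment. This means that
\[
\frac{\partial\sigma}{\partial u}=0\qquad\text{and}\qquad\frac{\partial\sigma}{\partial c_l}=y_l=u.
\]
The two mixed second derivatives of $\sigma$ are then $0$ and $1$, a contradiction.
\end{proof}

We can now show that nearly optimal choices have $\Sigma_2$ definitions. Say that a formula \emph{defines a position of length $i$} if it has exactly one solution $(x_1,\dots,x_i)$, and that solution lies in $I^i$. The position of length $0$ is defined by a true sentence.

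\begin{lemma}\label{lem:move}
Let $1\le i\le j$, and let a $\Sigma_2$ formula $\Phi$ define a position $x$ of length $i-1$. There is a $\Sigma_2$ formula $D$, of length polynomial in $|\Phi|$ and in the length of the sentence, such that $\Phi\wedge D$ defines a position $(x,y)$ with
\[
|g_i(x,y)-g_{i-1}(x)|\le\frac{\gamma}{4j}.
\]
\end{lemma}
\begin{proof}
The set $W_i(x,c)$ is infinite exactly when one of its coordinate projections contains an interval. This is a $\Sigma_3$ condition on $(x,c)$ of polynomial length. By Fact~\ref{fact:qe}, it is a Boolean combination of sign conditions on at most $2^q$ polynomials of degree at most $2^q$, where $q$ is polynomially bounded.

Substitute the value of $x$, and let $Q(c)$ be the product of those polynomials that are not identically zero. Near any $c$ with $Q(c)\ne0$, the condition has a constant truth value. By Lemma~\ref{lem:finite}(b), it must be false there. The nonzero polynomial $Q$ has degree at most $4^q$, so it does not vanish on the whole grid $\{0,\eta,2\eta,\dots,4^q\eta\}^n$, for any $\eta>0$. Let $\eta$ be the largest power of two with $n4^q\eta\le\gamma/(4j)$, and choose a grid point $c$ with $Q(c)\ne0$. Then $W_i(x,c)$ is finite, and $c$ has a $\Sigma_1$ definition of polynomial length.

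Let $y$ maximize $g_i(x,y)+c\cdot y$ on $I$ if $i$ is odd, and minimize it if $i$ is even. On $I$, the term $c\cdot y$ lies between $0$ and $\gamma/(4j)$. So $y$ satisfies the required inequality, and $y\in W_i(x,c)$ by Lemma~\ref{lem:finite}(a).

It remains to name $y$. Quantifying over $x$ subject to $\Phi$ gives a $\Sigma_2$ definition of the finite set $W_i(x,c)$ without parameters. By Lemma~\ref{lem:bounds}(b), this set is $L'$-bounded for a polynomially bounded $L'$. Now apply Lemma~\ref{lem:names} to its $\Sigma_1$ definition, in which $x$ remains a parameter. We obtain a $\Sigma_2$ formula $D(x,y)$ of polynomial length, whose only solution at the given $x$ is the chosen $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
Consider a game with $j$ moves, in which the first player makes the odd moves and the second player makes the even moves. Move $i$ is a $\Sigma_2$ formula $D_i(x_1,\dots,x_i)$ of length at most $\ell_i$. We choose the bounds $\ell_1,\dots,\ell_j$ in turn, each large enough for Lemma~\ref{lem:move} given the earlier ones. Since $j$ is constant, they are all polynomial. Move $i$ is \emph{legal} if $\Phi_i=D_1\wedge\dots\wedge D_i$ defines a position of length $i$. A player who makes the first illegal move loses. If all moves are legal, the first player wins exactly when the final position $x$ satisfies $g_j(x)>\theta$.

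The winner of a play can be computed in polynomial time with a $\SR{2}$ oracle. Legality takes three $\Sigma_2$ queries, which ask whether $\Phi_i$ has a solution, whether it has two, and whether it has one outside $I^i$. For the final condition, consider the sentence
\[
\exists x\ \bigl(\Phi_j(x)\ \wedge\ \exists x_{j+1}\in I\ \forall x_{j+2}\in I:\ \chi\bigr).
\]
It is $\Sigma_2$, since $\theta$ has a short existential definition. If $j$ is even, take $\chi$ to be $f>\theta$; the sentence then says that $g_j(x)>\theta$. If $j$ is odd, take $\chi$ to be $f\le\theta$; the sentence then says that $g_j(x)\le\theta$. Whether the first player has a winning strategy can therefore be decided in $(\Sigma_j^p)^{\SR{2}}$.

Suppose that $g_0>\theta$, and let the first player choose moves by Lemma~\ref{lem:move}. These moves are legal, and each lowers the current value $g_i(x_1,\dots,x_i)$ by at most $\gamma/(4j)$. A legal move of the second player cannot lower it. So either the second player makes an illegal move, or $g_j(x)\ge g_0-\gamma/4>\theta$ by (\ref{eq:gap}). In both cases the first player wins. If $g_0<\theta$, the same argument shows that the second player wins. By (\ref{eq:gap}), the first player has a winning strategy exactly when the sentence is true.
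\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:collapse}]
If $\SR{2}=\Pi_2\R$, then both positive and negative answers of a $\SR{2}$ oracle can be verified by $\Sigma_2$ sentences. As in the justification of (\ref{eq:easy}), guessing the answers gives $\NP^{\SR{2}}=\SR{2}$. By induction, $(\Sigma_j^p)^{\SR{2}}=\SR{2}$ for every $j$, and Theorem~\ref{thm:hier} gives the first claim. The second claim follows from the same theorem, because the polynomial hierarchy and the counting hierarchy each contain $(\Sigma_j^p)^A$ whenever they contain $A$.
\end{proof}

\end{document}
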